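# Dwork Functions and the Poles of Igusa Zeta Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using the function $\sum y_ih_i$ of Dwork cohomology, we show that Igusa's monodromy conjecture for polynomials is equivalent to its extension to arbitrarily singular degenerations of smooth affine complete intersections. We also show that a pole of the $p$-adic zeta function need not be a pole of the complex one.

## Introduction

Let $f$ be a nonconstant polynomial in $n$ variables over a number field $\Bbbk\subset\mathbb C$. For a prime $\mathfrak p$ of $\Bbbk$, let $K$ be the completion, $\mathcal O$ its ring of integers, $\varpi$ a uniformizer, and $q$ the order of the residue field. We have the zeta functions
$$Z_f(s)=\int_{\mathcal O^n}|f|^s|dx|,\qquad Z_f^{\mathbb C}(\varphi,s)=\int_{\mathbb C^n}|f|^{2s}\varphi\quad(\varphi\in C_c^\infty(\mathbb C^n)).$$
Igusa's monodromy conjecture [4], [13] is the following assertion.

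**(0.1)** *For almost all $\mathfrak p$, if $s_0$ is a pole of $Z_f$, then $\exp(2\pi i\,\mathrm{Re}\,s_0)$ is an eigenvalue of the local monodromy of $f$ at some complex point of $f^{-1}(0)$.*

Its strong form says that $\mathrm{Re}\,s_0$ is a root of the Bernstein–Sato polynomial $b_f$. This is known for $n=2$ [14]. See [19] for a survey, and [2], [10], [21] for recent work.

A. Dimca, F. Maaref, C. Sabbah and M. Saito [9] showed that the cohomology supported on $\{h_1=\dots=h_r=0\}$ is computed by the twisted de Rham complex of the *Dwork function* $\sum y_ih_i$, however singular this set may be. Here we apply the same function to zeta functions, in order to answer two questions about (0.1). Is the conjecture special to a smooth ambient space? Are the $p$-adic poles among the poles of $Z_f^{\mathbb C}$, on which the conjecture was modelled?

For the first question, consider a triple $(Y,w,\omega)$ over $\Bbbk$, where $Y$ is an affine variety and $w$ is a regular function on $Y$. Assume that $Y^*=\{w\ne0\}$ is dense and smooth with stably trivial tangent bundle, and that $\omega$ is a nowhere vanishing form of top degree on $Y^*$. For example, $Y^*$ may be any smooth complete intersection in an affine space or a torus. We call such a triple a *degeneration*, and put
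$$Z_Y(s)=\int_{Y(\mathcal O)}|w|^s|\omega|$$
for almost all $\mathfrak p$. Nothing is assumed along $w=0$. There $Y$ need not be normal, Cohen–Macaulay or $\mathbb Q$-Gorenstein, and $\omega$ may have any zeros and poles.

**0.2. Theorem.** *Conjecture (0.1) holds for all polynomials over $\Bbbk$ if and only if the following holds for all degenerations over $\Bbbk$. For almost all $\mathfrak p$, if $s_0$ is a pole of $Z_Y$, then $\exp(2\pi i\,\mathrm{Re}\,s_0)$ is an eigenvalue of the local monodromy of $w$ at some complex point of $w^{-1}(0)\subset Y$.*

Extensions of (0.1) to singular surfaces with other choices of forms or discrepancies are known to fail [11], [16]. By (0.2), a counterexample on a single degeneration would disprove Igusa's conjecture itself.

The proof uses the polynomial $F=w^M+\sum y_ih_i$, where the $h_i$ define $Y^*$. The equations $h_i=0$ may have extra components inside $w=0$. The point is that a large prime $M$ separates the contribution of $Y$ from that of these components, both for the poles and for the eigenvalues. The zeta function of $\sum y_ih_i$ was studied by M. Mustață [15]. Adding a large power of a function is the method of Iomdin and Lê; see [12], [17].

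As an application, let $X$ be a smooth projective variety of dimension $n$ over $\Bbbk$. Let $D=\bigcup D_j$ be a divisor with simple normal crossings which is the support of an effective ample divisor. Let $\sigma$ be a rational section of $K_X^{\otimes d}$ with divisor $d\sum(\alpha_j-1)D_j$, where no $\alpha_j$ is an integer. The branches of $\sigma^{1/d}$ span a local system $L$ on $U=X\setminus D$. For almost all $\mathfrak p$ the principal value integral of $|\sigma|^{1/d}$ is
$$PV=q^{-n}\sum_I\#D_I^\circ(\mathbb F_q)\prod_{j\in I}\frac{q-1}{q^{\alpha_j}-1},$$
where $D_I^\circ$ is the set of points lying exactly on the $D_j$ with $j\in I$.

**0.3. Corollary.** *Assume (0.1) for all polynomials. If $U$ has stably trivial tangent bundle and $H^\bullet(U(\mathbb C),L)=0$, then $PV=0$ for almost all $\mathfrak p$.*

J. Denef and Ph. Jacobs [6] conjectured such a vanishing with a view to proving (0.1); see also [20]. For these pairs it is thus a necessary step.

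We turn to the second question. D. Davis, A. Lőrincz and R. Yang [3] proved that the largest nontrivial root of $b_f$ is always a pole of $Z_f^{\mathbb C}$. Using an example of Saito [18], they also showed that other roots need not be poles. It remained possible that the roots required by the conjecture always are. For $k\ge2$, define a polynomial in $2k+4$ variables by
$$F=t^{2k}-z^2+y\,(Q(u)-t^2),\qquad Q(u)=u_1u_2+\dots+u_{2k-1}u_{2k}+u_{2k+1}^2 .$$

**0.4. Theorem.**

(i) *For every $p$-adic field with $p$ odd, $-5/2$ is a pole of $Z_F$.*

(ii) *The largest pole of $Z_F^{\mathbb C}$ in $\frac12+\mathbb Z$ is $-k-\frac32$. In particular $Z_F^{\mathbb C}(\varphi,s)$ is holomorphic at $-5/2$ for every $\varphi$.*

(iii) *The Gelfand–Leray form $dx/dF$ is exact on the Milnor fiber $\{F=1\}$.*

(iv) *Nevertheless $-5/2$ is a root of $b_F$.*

So the distance from a $p$-adic pole to the nearest complex pole in its class modulo $\mathbb Z$ can be arbitrarily large. In [10], [14] the root attached to a pole is obtained from a cycle on which $dx/df$ has a nonzero period. By (ii) and (iii), neither this method nor a comparison with $Z_f^{\mathbb C}$ can prove the strong form in general.

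We neither prove nor disprove (0.1) or its strong form in this paper.

Section 1 collects the facts we use. Theorem (0.2) and Corollary (0.3) are proved in §2, and Theorem (0.4) in §3.

## 1. Review on Zeta Functions and Nearby Cycles

**1.1.** *$p$-adic integrals.* Let $(Y,w,\omega)$ be a degeneration. Take a log resolution on which $w$ and $\omega$ have divisors $\sum N_jE_j$ and $\sum(\nu_j-1)E_j$. Then $Z_Y$ converges for $\mathrm{Re}\,s\gg0$ and is a rational function of $q^{-s}$. The real parts of its poles lie in the finite set $\{-\nu_j/N_j\}$. For almost all $\mathfrak p$ we have Denef's formula
$$Z_Y(s)=q^{-\dim Y}\sum_I\#E_I^\circ(\mathbb F_q)\prod_{j\in I}\frac{q-1}{q^{\nu_j+N_js}-1}.\tag{1.1.1}$$
Similarly, let $\|h\|=\max|h_i|$ for polynomials $h_i$, and suppose that the ideal $(h)$ has divisor $\sum b_jE_j$ on a log resolution. Then the poles of $\int\|h\|^s|dx|$ have real parts in $\bigcup_j b_j^{-1}\mathbb Z$. See [4], [13].

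**1.2.** *Nearby cycles.* Let $f$ be a regular function on a complex variety $W$. The cohomology of its Milnor fibers is given by the stalks of the nearby cycle complex $\psi_f\mathbb C_W$. For a root of unity $\mu$, let $\chi_\mu(f)(x)$ be the Euler characteristic of the generalized $\mu$-eigenspace of the stalk at $x\in f^{-1}(0)$. We use the following facts [8].

(a) For a constructible complex $C$, the complex $\psi_fC$ depends only on the restriction of $C$ to $\{f\ne0\}$. The functor $\psi_f$ commutes with proper direct images.

(b) If $W$ is smooth and $\mu$ is an eigenvalue at some point, then $\chi_\mu(f)$ is not identically zero. Indeed, the $\mu$-part of $\psi_f\mathbb C_W$ is a nonzero shifted perverse sheaf. So it is concentrated in one degree at a general point of a component of its support. This remark is due to Denef [5].

(c) If $f=\prod z_j^{b_j}$ in local coordinates, each eigenvalue satisfies $\mu^{b_j}=1$ for all $j$.

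(d) If $\mu$ is an eigenvalue for $f^M$ at $x$, then $\mu^M$ is an eigenvalue for $f$ at $x$.

**1.3.** *Bernstein–Sato polynomials.* The polynomial $b_f$ is the minimal polynomial of $s$ on $\mathcal D[s]f^s/\mathcal D[s]f^{s+1}$. It satisfies an equation $b_f(s)f^s=P(s)f^{s+1}$ [1]. The local polynomials $b_{f,x}$ are defined in the same way, and they have rational roots.

If $f$ is weighted homogeneous of degree $1$ with an isolated singularity, the roots of $b_f$ are $-1$ and the negatives of the weights of the forms $x^adx$, where $x^a$ runs over a monomial basis of the Jacobian algebra. See [19].

**1.4. Lemma.** *Suppose that $b_{f,x}(s_0+i)\ne0$ for all integers $i\ge0$ and all $x$ in an open set $\Omega\subset\mathbb C^n$. Then, for every $j\in\mathbb Z$, the distribution $f^{-j}|f|^{2s}$ on $\Omega$ is holomorphic at $s_0$.*

*Proof.* Antiholomorphic operators commute with holomorphic functions. So the conjugate of the local functional equation gives
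$$b_{f,x}(s)\,f^{-j}|f|^{2s}=\bar P(s)\big(\bar f\,f^{-j}|f|^{2s}\big)$$
for $\mathrm{Re}\,s\gg0$. Iterate this $l$ times. For $l$ large, the function $\bar f^{\,l}f^{-j}|f|^{2s}$ is continuous in $x$ and holomorphic in $s$ near $s_0$. The factor $\prod_{i<l}b_{f,x}(s+i)$ does not vanish at $s_0$. ∎

## 2. Singular Ambient Spaces

**2.1. Lemma.** *Let $(Y,w,\omega)$ be a degeneration. There are a closed embedding $Y\subset X=\mathbb A^N$ of codimension $r\ge2$, with $w$ one of the coordinates, and polynomials $h_1,\dots,h_r$ with the following properties. They define $Y^*$ as a subscheme of $\{w\ne0\}$, and $dx/dh_1\cdots dh_r=\pm w^a\omega$ on $Y^*$ for some $a\in\mathbb Z$.*

*Proof.* Embed $Y$ in an affine space with $w$ as a coordinate, and let $I$ be the ideal of $Y^*$ in $R=\Bbbk[x,w^{-1}]$. The conormal module $I/I^2$ is stably free. After adding coordinates which vanish on $Y$, it is free of rank at least $2$.

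Choose polynomials $h_i\in I$ giving a basis. By Nakayama's lemma there is $g\in1+I$ with $gI\subset(h)$. We have $dx/dh=e\,\omega$ for a unit $e$ on $Y^*$. Lift $e$ to $\tilde e\in R$, and take $b$ so large that $w^b/e$ is regular on $Y$.

Now add a coordinate $v$ and the equation $v\,g\,\tilde e-w^b=0$. Over $\{w\ne0\}$ this equation forces $g\ne0$. So the new equations define the graph of $w^b/e$ over $Y^*$, whose closure is isomorphic to $Y$. The new Gelfand–Leray form is $\pm\omega$. Clearing the denominator of the last equation multiplies it by a power of $w$. ∎

Multiplying $\omega$ by $w^a$ shifts the poles by an integer. So we may assume $\omega=dx/dh$. On $X\times\mathbb A^r$ put
$$G=\sum_{i=1}^r y_ih_i,\qquad F=w^M+G .$$
By the Nullstellensatz there is $A\ge1$ such that $w^A$ lies in the ideal generated by the $h_i$ and the $r\times r$ minors of their Jacobian matrix.

**2.2. Proposition.** *Let $M\ge2A$. For almost all $\mathfrak p$ we have*
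$$Z_F(s)=Z_G(s)+q^{-r}\,\frac{(1-q^{-s})(1-q^{-s-r-1})}{(1-q^{-s-1})(1-q^{-s-r})}\;Z_Y\big(M(s+r)\big).\tag{2.2.1}$$

*Proof.* We discard the primes at which the $h_i$, or the expression for $w^A$, are not integral. For $e\ge0$, let $V_e$ be the volume for $|\omega|$ of the set $\{\mathrm{ord}\,w=e\}\subset Y(\mathcal O)$. We first show that
$$\mathrm{vol}\{x\in\mathcal O^N:\mathrm{ord}\,w=e,\ h(x)\in B\}=V_e\,\mathrm{vol}(B)\tag{2.2.2}$$
for every measurable set $B\subset\varpi^{Me+1}\mathcal O^r$.

Let $x_0$ satisfy $\mathrm{ord}\,w(x_0)=e$ and $h(x_0)\in\varpi^{Me+1}\mathcal O^r$. Some minor has order $\delta\le Ae$ at $x_0$. Write $x=(x',x'')$ so that this minor is the determinant of $J=\partial h/\partial x'(x_0)$. Put $\varrho=Ae+1$, and consider the ball $\mathfrak B=x_0+\varpi^\varrho\mathcal O^N$. On $\mathfrak B$ we have $\mathrm{ord}\,w=e$, and the minor has order $\delta$.

Fix $x''$. Since $\varrho>\delta$, the map $x'\mapsto J^{-1}h(x',x'')$ is an isometry of $x_0'+\varpi^\varrho\mathcal O^r$ onto a ball of the same radius. Hence $x'\mapsto h(x',x'')$ is a bijection onto a coset of $\varpi^\varrho J\mathcal O^r$, and it multiplies volumes by $q^{-\delta}$.

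This lattice contains $\varpi^{Me+1}\mathcal O^r$, because $\varrho+\delta\le Me+1$. So the coset contains $B$ if it contains $0$, and is disjoint from $B$ otherwise. On $Y\cap\mathfrak B$ we have $|\omega|=q^\delta|dx''|$. Integrating over $x''$ and summing over the balls gives (2.2.2).

Now put $c(s)=(1-q^{-1})/(1-q^{-s-1})$. We have
$$\int_{\mathcal O^r}|w^M+y\cdot h|^s|dy|=\begin{cases}|w|^{Ms}&\text{if }\|h\|<|w|^M,\\ c(s)\|h\|^s&\text{otherwise,}\end{cases}$$
and $Z_G(s)=c(s)\int\|h\|^s|dx|$. By (2.2.2), for $\mathrm{Re}\,s\gg0$,
$$\begin{aligned}Z_F(s)-Z_G(s)&=\sum_{e\ge0}V_e\int_{\varpi^{Me+1}\mathcal O^r}\big(q^{-Mes}-c(s)\|\zeta\|^s\big)|d\zeta|\\&=\Big(q^{-r}-c(s)\frac{(1-q^{-r})q^{-s-r}}{1-q^{-s-r}}\Big)\sum_{e\ge0}V_e\,q^{-Me(s+r)} .\end{aligned}$$
This is (2.2.1). ∎

**2.3.** We next compute the eigenvalues of $F$. By Hironaka's theorem there is a projective birational morphism $\pi:\tilde X\to X$, with $\tilde X$ smooth, having the following properties.

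- Outside $\{h=w=0\}$ it is the blow-up of $Y^*$.
- The ideal $(h)$ becomes locally principal, and its divisor together with that of $w$ has simple normal crossing support.
- The closure $E$ of $\pi^{-1}(Y^*)$ is smooth.

The divisor $E$ has multiplicity $1$ in the divisor of $(h)$, and every other component of that divisor lies in $\{w=0\}$. Let $b_{\max}$ be the largest multiplicity in it.

**2.4. Proposition.** *Let $M>b_{\max}$, and let $\mu$ be a root of unity of order greater than $b_{\max}$. Then on $F^{-1}(0)$,*
$$\chi_\mu(F)(x,y)=\begin{cases}\chi_\mu(w^M|_Y)(x)&\text{if }x\in Y\text{ and }y=0,\\0&\text{otherwise.}\end{cases}$$

*Proof.* Let $\Pi=\pi\times\mathrm{id}:\tilde X\times\mathbb A^r\to X\times\mathbb A^r$ and $\tilde F=F\circ\Pi$. Locally on $\tilde X$ we can write
$$w=z^a,\qquad h_i=z^b\,\xi\,\tilde h_i .$$
Here $z_1,\dots,z_l$ define the components of $\{w=0\}$ through the point considered, $\xi$ defines $E$ (or $\xi=1$), and the $\tilde h_i$ have no common zero. If $l=0$, we read $z^a$ as a unit.

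Put $\eta=\sum y_i\tilde h_i$. It has nonzero differential along $\mathbb A^r$, and
$$\tilde F=z^{Ma}+z^b\xi\eta=z^b\big(z^{Ma-b}+\xi\eta\big).$$
All exponents $Ma_j-b_j$ are positive. The equations $\xi=\eta=0$ define a smooth closed subvariety $\Sigma\subset E\times\mathbb A^r$.

At a zero of $\tilde F$ outside $\Sigma$, one of $\xi,\eta$ is invertible. Then $z^{Ma-b}+\xi\eta$ is either a unit, or a coordinate independent of the $z_j$. So $\chi_\mu(\tilde F)=0$ there by (1.2)(c).

At a zero of $\tilde F$ on $\Sigma$, the functions $z_j,\xi,\eta$ are part of a coordinate system. In these coordinates $\tilde F$ is weighted homogeneous with positive weights. Its Milnor fiber is $\{z^{Ma}+z^b\xi\eta=1\}$, and its monodromy is a diagonal automorphism of finite order. This automorphism commutes with the action $(\xi,\eta)\mapsto(\theta\xi,\theta^{-1}\eta)$ of $\mathbb C^*$. So the Lefschetz numbers of its powers can be computed on the fixed locus $\{z^{Ma}=1,\ \xi=\eta=0\}$. Thus
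$$\chi_\mu(\tilde F)=\chi_\mu(w^M|_\Sigma)\ \text{ on }\Sigma,\qquad\chi_\mu(\tilde F)=0\ \text{ elsewhere.}\tag{2.4.1}$$

We integrate both sides over $\Pi^{-1}(x,y)$ with respect to the Euler characteristic, using (1.2)(a). Write $\gamma=\chi_\mu(w^M|_Y)(x)$ if $x\in Y$, and $\gamma=0$ otherwise.

Over $\{F\ne0\}$ the morphism $\Pi$ is the blow-up of $Y^*\times\mathbb A^r$, on which $F=w^M$. So there
$$R\Pi_*\mathbb C=\mathbb C\oplus\bigoplus_{i=1}^{r-1}\mathbb C_{Y^*\times\mathbb A^r}[-2i].$$
Hence the integral of $\chi_\mu(\tilde F)$ is $\chi_\mu(F)(x,y)+(r-1)\gamma$.

Over $\{w\ne0\}$ we have
$$\Sigma=Y^*\times\{(v,y)\in\mathbb P^{r-1}\times\mathbb A^r:v\cdot y=0\}.$$
The fiber of the second factor over $y$ is $\mathbb P^{r-1}$ if $y=0$, and $\mathbb P^{r-2}$ otherwise. So the integral of $\chi_\mu(w^M|_\Sigma)$ is $r\gamma$ if $y=0$, and $(r-1)\gamma$ otherwise. The assertion follows from (2.4.1). ∎

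**2.5.** *Proof of* (0.2). Conjecture (0.1) is the case $Y=\mathbb A^n$, $w=f$, $\omega=dx$ of the assertion for degenerations.

Conversely, assume (0.1) for all polynomials, and let $(Y,w,\omega)$ be as in (2.1). If $w^{-1}(0)$ is empty, then $Z_Y$ is constant for almost all $\mathfrak p$. Otherwise $1$ is an eigenvalue, so only poles with nonintegral real part need to be considered.

Choose a prime $M$ larger than $2A$, than $b_{\max}$, and than the absolute values of the numerators of the finitely many candidate real parts in (1.1). This choice does not depend on $\mathfrak p$.

Let $s_0$ be a pole of $Z_Y$ with $\mathrm{Re}\,s_0\notin\mathbb Z$. Put
$$s_1=s_0/M-r,\qquad\mu=\exp(2\pi i\,\mathrm{Re}\,s_1).$$
The order of $\mu$ is divisible by $M$. Hence $Z_G$ is holomorphic at $s_1$ by (1.1), and the fraction in (2.2.1) is finite and nonzero there. So $s_1$ is a pole of $Z_F$.

By (0.1) for $F$, the number $\mu$ is an eigenvalue for $F$, except for finitely many $\mathfrak p$. By (1.2)(b) and (2.4), it is an eigenvalue for $w^M$ at a point of $Y$. By (1.2)(d), $\mu^M=\exp(2\pi i\,\mathrm{Re}\,s_0)$ is an eigenvalue for $w$ at that point. ∎

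**2.6.** *Proof of* (0.3). Let $H=\sum m_jD_j$ be ample with all $m_j>0$. For $c\gg0$ the line bundle $\mathcal L=K_X^{-1}(cH)$ is ample. Moreover $\sigma^{-1}$ gives a section $w$ of $\mathcal L^d$ with divisor $\sum n_jD_j$, where
$$n_j=d(cm_j+1-\alpha_j)>0 .$$

Let $Y=\mathrm{Spec}\bigoplus_{i\ge0}H^0(X,\mathcal L^i)$ be the cone. It is resolved by $V=\mathrm{Spec}_X\mathrm{Sym}\,\mathcal L$. The canonical bundle of $V$ is the pull-back of $K_X\otimes\mathcal L=\mathcal O(cH)$. So we get a form $\omega$ on $V$ whose divisor is the pull-back of $cH$. The open set $Y^*$ is a $\mathbb G_m$-torsor over $U$. Hence $(Y,w,\omega)$ is a degeneration.

The numerical data $(N,\nu)$ are $(d,1)$ for the zero section, and $(n_j,1+cm_j)$ for the pull-back of $D_j$. We have $1+cm_j-n_j/d=\alpha_j$. By (1.1.1), the residue of $Z_Y$ at $-1/d$ is therefore a nonzero multiple of $PV$.

It remains to see that $\mu=\exp(-2\pi i/d)$ is not an eigenvalue. Away from the vertex, $w$ has normal crossings with multiplicities $n_j$. Since $\alpha_j\notin\mathbb Z$, we have $\mu^{n_j}\ne1$, and (1.2)(c) applies.

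At the vertex the Milnor fiber is $\{w=1\}$, the $\mu_d$-covering of $U$ defined by $\sigma$. The $\mu$-eigenspace of its cohomology is the cohomology of $L$ or of its complex conjugate, according to the sign convention. Both vanish. So (0.2) gives $PV=0$ for almost all $\mathfrak p$. ∎

**2.7.** *Remarks.* (i) Propositions (2.2) and (2.4) are unconditional. They turn any degeneration which violates the assertion of (0.2) into an explicit polynomial which violates (0.1).

(ii) The hypothesis on the tangent bundle is used only in (2.1). We do not know whether it can be removed.

## 3. Comparison with the Complex Zeta Function

**3.1.** From now on $F$ is the polynomial of (0.4), and $x=(t,u,y,z)$. It is weighted homogeneous of degree $1$ for the weights
$$\mathrm{wt}\,t=\mathrm{wt}\,u_i=\frac1{2k},\qquad\mathrm{wt}\,y=1-\frac1k,\qquad\mathrm{wt}\,z=\frac12 .$$
The sum of the weights is $5/2$. Let $\mathcal E$ be the Euler vector field, so that $\mathcal EF=F$.

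The singular locus is the union of the $y$-axis and the cone $\{y=t=z=Q=0\}$. We describe $F$ at its points other than the origin.

On the $y$-axis, $F$ is a nondegenerate quadratic form in $2k+3$ local coordinates, by the Morse lemma with a parameter. The local roots are $-1$ and $-k-\frac32$.

On the cone, $v=Q-t^2$ is a local coordinate, and $F=t^{2k}-z^2+yv$. The local roots are $-1$ and $-\frac32-\frac i{2k}$ for $0<i<2k$.

Consequently:

**(3.1.1)** *Away from the origin, the only root of a local $b$-function of $F$ in $\frac12+\mathbb Z$ is $-k-\frac32$.*

**3.2.** *Proof of* (0.4)(i). Let $\psi$ be an additive character of $K$ which is trivial on $\mathcal O$ but not on $\varpi^{-1}\mathcal O$. Put $a_0=1$, and for $m\ge1$ put
$$a_m=\int_{\mathrm{ord}\,\lambda=-m}\int\psi(\lambda F)\,|dx|\,|d\lambda| .$$
Then $a_0+\dots+a_m=q^m\,\mathrm{vol}\{\mathrm{ord}\,F\ge m\}$. With $T=q^{-s-1}$ and $\mathcal A(T)=\sum a_mT^m$, this gives
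$$q^{-s}Z_F(s)=1-\frac{1-q^{-s}}{1-T}\,\mathcal A(T).$$
So we have to show that $\mathcal A$ has a pole at $T=q^{3/2}$.

For $c\in\mathcal O$ of order $e$, the number $q^j\,\mathrm{vol}\{z:z^2\equiv c^2\bmod\varpi^j\}$ equals $q^{\lfloor j/2\rfloor}$ if $j\le2e$, and $2q^e$ if $j>2e$. Hence, for $j\ge1$ and with $\varepsilon=1-q^{-1}$,
$$d_j(c):=\int_{\mathrm{ord}\,\lambda=-j}\int_{\mathcal O}\psi(\lambda(c^2-z^2))=\begin{cases}\varepsilon q^{j/2}&j\text{ even},\ j\le2e,\\q^e&j=2e+1,\\0&\text{otherwise.}\end{cases}$$
For $\mathrm{ord}\,\lambda=-j$, each hyperbolic plane in $Q$ contributes a factor $q^{-j}$ to $\int\psi(\lambda Q)$. So
$$v_m(t):=q^m\,\mathrm{vol}\{u:Q(u)\equiv t^2\bmod\varpi^m\}=1+\sum_{j=1}^mq^{-jk}d_j(t).$$
Integration over $y$ imposes the condition $Q\equiv t^2\bmod\varpi^m$. We get
$$a_m=q^{-m}\int_{\mathcal O}d_m(t^k)\,v_m(t)\,|dt|.\tag{3.2.1}$$

Put $\rho=q^{1-2k}$. Summing the series gives $v_\infty(t)=c_0+c_1\rho^{\,\mathrm{ord}\,t}$, where
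$$c_0=1+\frac{\varepsilon\rho}{1-\rho},\qquad c_1=q^{-k}-\frac{\varepsilon\rho}{1-\rho}=\frac{q^{-k}(1+q^{-k})(1-q^{1-k})}{1-\rho}.$$
Since $k\ge2$, we have $c_1>0$.

Put $W=T^2/q$. For $\mathrm{ord}\,t=e$ we have
$$\sum_{m\ge1}(T/q)^md_m(t^k)=\varepsilon\,(W+\dots+W^{ke})+(T/q)W^{ke}.$$
Multiplying by $\theta^e$ and integrating over $t$, we obtain
$$B(\theta)=\frac{\varepsilon^2W}{(1-W)(1-\theta/q)}+\Big(\frac Tq-\frac{\varepsilon W}{1-W}\Big)\frac{\varepsilon}{1-\theta W^k/q}.$$

The product $d_m(t^k)\,(v_\infty(t)-v_m(t))$ vanishes unless $m=2i$ with $1\le i\le\mathrm{ord}\,t$. In that case
$$v_\infty(t)-v_m(t)=\rho^i\big(v_\infty(\varpi^{-i}t)-1\big).$$
With $c_2=\int_{\mathcal O}(v_\infty-1)\,|dt|$, formula (3.2.1) now gives
$$\mathcal A(T)=1+c_0B(1)+c_1B(\rho)-\varepsilon c_2\,\frac{\rho W/q}{1-\rho W/q}.\tag{3.2.2}$$

At $T=q^{3/2}$ we have $W=q^2$. The only denominator which vanishes there is
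$$1-\rho W^k/q=1-(T/q^{3/2})^{2k}.$$
Its coefficient is $c_1\varepsilon\big(q^{1/2}+q/(q+1)\big)$, which is positive. This proves (i). ∎

We now consider the top Dwork cohomology of $F$,
$$\mathcal H=H^{2k+4}(\Omega^\bullet,d+dF\wedge)=\mathbb C[x]\Big/\sum_i\Big(\frac{\partial}{\partial x_i}+\frac{\partial F}{\partial x_i}\Big)\mathbb C[x].$$

**3.3. Lemma.** *Every monomial whose weight is an integer at most $k-2$ vanishes in $\mathcal H$. In particular $1$ vanishes.*

*Proof.* Write $\equiv$ for equality in $\mathcal H$. We first reduce to monomials in $y$ and $t$. Each step preserves the weight or lowers it by an integer.

The relation for $z$ gives $2zg\equiv\partial g/\partial z$. So we may assume that $z$ does not occur.

A vector field $\vartheta\in\mathfrak{so}(Q)$ kills $F$ and has zero divergence, so $\vartheta g\equiv0$. By complete reducibility, we may assume that $u$ occurs only through $Q$.

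The relation for $y$ gives $Qg\equiv t^2g-\partial g/\partial y$. So we may assume that $Q$ does not occur.

Let $e(i,j)$ be the class of $g=y^it^j$. Summing the relations for the $u_a$, applied to $u_ag$, gives $(2k+1)g+2yQg\equiv0$. Also $yQg\equiv yt^2g-(i+1)g$. Hence
$$2\,e(i+1,j+2)=(2i+1-2k)\,e(i,j).\tag{3.3.1}$$
The coefficient on the right is odd, and so is never zero.

The relation for $t$, applied to $y^it^{j+1}$, reads
$$(j+1)\,e(i,j)+2k\,e(i,j+2k)-2\,e(i+1,j+2)=0.$$
Together with (3.3.1) this gives
$$(j-2i+2k)\,e(i,j)+2k\,e(i,j+2k)=0.\tag{3.3.2}$$

Taking $(i,j)=(k,0)$ in (3.3.2), we get $e(k,2k)=0$. Then $e(0,0)=0$ by (3.3.1).

The weight of $y^it^j$ is $i+\nu$, where $\nu=(j-2i)/2k$. Assume that it is an integer. If $\nu\ge0$, then $e(i,j)$ is a multiple of $e(0,2k\nu)$ by (3.3.1), and hence of $e(0,0)$ by (3.3.2). So it vanishes. If $\nu<0$, then $i\ge k|\nu|$, and the weight is at least $k-1$. ∎

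**3.4.** *Proof of* (0.4)(ii), (iii). Let $x^a$ be a monomial of integral weight $l\le k-2$. By (3.3) there is a polynomial form $\eta$ with $d\eta+dF\wedge\eta=x^adx$. Let $\eta_j$ be its component of weight $\frac52+l+j$, for $j\in\mathbb Z$. Then $d\eta_j+dF\wedge\eta_{j-1}$ equals $x^adx$ for $j=0$, and vanishes otherwise. Therefore
$$F^sx^adx=d\eta(s),\qquad\eta(s)=\sum_j\frac{\Gamma(s+1)}{\Gamma(s+1-j)}\,F^{s-j}\eta_j .\tag{3.4.1}$$
The sum is finite, and its coefficients are holomorphic for $s\notin\mathbb Z$.

Suppose that the distribution $|F|^{2s}$ has a pole at $s_0=-\frac52-l$, where $l$ is an integer at most $k-2$. Let $S\ne0$ be its leading Laurent coefficient. By (1.4) and (3.1.1), $S$ is supported at the origin. So
$$S=\sum c_{ab}\,\partial^a\bar\partial^{\,b}\delta .$$
We have $\mathcal ES=s_0S$, and $\mathcal E$ acts on $\partial^a\bar\partial^{\,b}\delta$ by the scalar $-\frac52-\mathrm{wt}\,x^a$. Hence $\mathrm{wt}\,x^a=l$ whenever $c_{ab}\ne0$.

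Fix such a pair $(a,b)$, and let $\chi$ be a test function equal to $1$ near the origin. Then the integral
$$\int|F|^{2s}x^a\bar x^b\chi\;dx\wedge d\bar x$$
has a pole at $s_0$. On the other hand, by (3.4.1) and Stokes' formula, for $\mathrm{Re}\,s\gg0$ it equals
$$-\sum_j\frac{\Gamma(s+1)}{\Gamma(s+1-j)}\int F^{-j}|F|^{2s}\,\bar x^b\;\partial\chi\wedge\eta_j\wedge d\bar x .$$
The form $\partial\chi$ is supported away from the origin. So this expression is holomorphic at $s_0$, by (1.4) and (3.1.1). This is a contradiction.

Finally, $-k-\frac32$ is a pole at the nonzero points of the $y$-axis. There $F$ is a nondegenerate quadratic form in $2k+3$ variables, and its integral against a Gaussian is a constant multiple of $\Gamma(s+1)\Gamma(s+k+\frac32)$ up to an exponential factor; see [13]. This proves (ii).

For (iii), take $x^a=1$ and $s=-5/2$ in (3.4.1). Near $\{F=1\}$, use the branch of $F^{1/2}$ which equals $1$ there. The form $\eta(s)$ has weight $0$. So Cartan's formula gives
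$$F^s\iota_{\mathcal E}dx=-d\,\iota_{\mathcal E}\eta(s).$$
The restriction of the left-hand side to $\{F=1\}$ is $dx/dF$. ∎

**3.5.** *Proof of* (0.4)(iv). After a complex linear change of coordinates,
$$F=t^{2k}+z^2+iy\,(|u|^2-t^2),\qquad|u|^2=\sum u_a^2 .$$
We restrict this function to $\mathbb R^{2k+4}$, where $\mathrm{Re}\,F\ge0$, and use the principal branch of $F^s$.

Let $\beta$ be a smooth function supported in $[-1,1]$ and equal to $1$ near $0$. Let $\theta$ be a test function on $\mathbb R$ equal to $1$ on $[0,2]$. Put
$$\varphi=\beta(t)\beta(y)\beta(z)\,\theta(|u|^2),\qquad I(\lambda)=\int e^{-\lambda F}\varphi .$$

Integrate first over $y$ and $u$. Up to an error $O(\lambda^{-\infty})$, uniform for $|t|\le1$, the result is a positive constant times
$$\lambda^{-k-1/2}\,g(\lambda t^2),\qquad g(\tau)=\int_0^\infty\hat\beta(r-\tau)\,r^{k-1/2}\,dr .$$
The Fourier transform $\hat\beta$ decreases rapidly, has integral $2\pi$, and has vanishing higher moments. So Taylor's formula gives
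$$g(\tau)=2\pi\,\tau^{k-1/2}+O\big((1+\tau)^{-1}\big)\qquad(\tau\ge0).$$
We have $\int_{\mathbb R}e^{-\lambda t^{2k}}|t|^{2k-1}dt=1/(k\lambda)$. Integrating over $t$ and $z$, we obtain
$$I(\lambda)=C\lambda^{-5/2}+O(\lambda^{-k-3/2})\qquad\text{with }C>0 .$$

For $-\frac12<\mathrm{Re}\,s<0$,
$$\int F^s\varphi=\frac1{\Gamma(-s)}\int_0^\infty I(\lambda)\,\lambda^{-s-1}d\lambda .$$
Hence the continuation of $\int F^s\varphi$ has a pole at $-5/2$. By the functional equation, $s_0=-\frac52+j$ is a root of $b_F$ for some integer $j\ge0$.

It remains to show that $j=0$. Let $\mathcal M$ be the generalized $s_0$-eigenspace of $s$ on $\mathcal D[s]F^s/\mathcal D[s]F^{s+1}$. It is nonzero, and it is supported at the origin by (3.1.1). By Kashiwara's equivalence it is a direct sum of copies of $\mathbb C[\partial]\delta$. So the eigenvalues of $\mathcal E$ on $\mathcal M$ are at most $-5/2$.

The component of $F^s$ in $\mathcal M$ is nonzero. It is killed by a power of $\mathcal E-s_0$, since $\mathcal EF^s=sF^s$. Thus $s_0\le-5/2$, and $j=0$. This completes the proof of (0.4). ∎

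**3.6.** *Remarks.* (i) Formula (3.2.2) is the same rational function of $q$ and $q^{-s}$ for all $K$. Its limit for $q\to1$ gives the topological zeta function of Denef and Loeser [7]. The constant $c_1$ tends to $2(k-1)/(2k-1)$, and the pole at $-5/2$ survives in the limit.

(ii) The example comes from Huygens' principle for a light cone of even dimension. The period of the quadric $Q(u)=t^2$ is a constant multiple of $t^{2k-1}$. Over $\mathbb C$ it gives the density $|t^{2k-1}|^2$, which is smooth at $t=0$. Over $K$ and over $\mathbb R$ it gives $|t|^{2k-1}$, which is not. The first fact accounts for (0.4)(ii), and the second for (0.4)(i) and (iv).

## References

[1] I. N. Bernstein, The analytic continuation of generalized functions with respect to a parameter, Funct. Anal. Appl. 6 (1972), 273–285.

[2] N. Budur, Q. Shi and H. Zuo, The monodromy conjecture for remarkable poles, arXiv:2611.30999.

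[3] D. Davis, A. C. Lőrincz and R. Yang, Archimedean zeta functions, singularities, and Hodge theory, arXiv:2412.07849.

[4] J. Denef, Report on Igusa's local zeta function, Sém. Bourbaki 741, Astérisque 201–203 (1991), 359–386.

[5] J. Denef, Degree of local zeta functions and monodromy, Compos. Math. 89 (1993), 207–216.

[6] J. Denef and Ph. Jacobs, On the vanishing of principal value integrals, C. R. Acad. Sci. Paris 326 (1998), 1041–1046.

[7] J. Denef and F. Loeser, Caractéristiques d'Euler–Poincaré, fonctions zêta locales et modifications analytiques, J. Amer. Math. Soc. 5 (1992), 705–720.

[8] A. Dimca, Sheaves in Topology, Springer, 2004.

[9] A. Dimca, F. Maaref, C. Sabbah and M. Saito, Dwork cohomology and algebraic $\mathcal D$-modules, Math. Ann. 318 (2000), 107–125.

[10] A. Esterov, The monodromy conjecture for high-order poles, and norms of residue antiderivatives, arXiv:2610.22111.

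[11] L. Fonteyne and W. Veys, On a generalized monodromy conjecture for curves using differential forms, arXiv:2602.13109.

[12] G. Guibert, F. Loeser and M. Merle, Iterated vanishing cycles, convolution, and a motivic analogue of a conjecture of Steenbrink, Duke Math. J. 132 (2006), 409–457.

[13] J. Igusa, An Introduction to the Theory of Local Zeta Functions, AMS/IP Stud. Adv. Math. 14, 2000.

[14] F. Loeser, Fonctions d'Igusa $p$-adiques et polynômes de Bernstein, Amer. J. Math. 110 (1988), 1–21.

[15] M. Mustață, Bernstein–Sato polynomials for general ideals vs. principal ideals, Proc. Amer. Math. Soc. 150 (2022), 3655–3662.

[16] B. Rodrigues, On the monodromy conjecture for curves on normal surfaces, Math. Proc. Cambridge Philos. Soc. 136 (2004), 313–324.

[17] M. Saito, On Steenbrink's conjecture, Math. Ann. 289 (1991), 703–716.

[18] M. Saito, $\mathcal D$-modules generated by rational powers of holomorphic functions, Publ. RIMS, Kyoto Univ. 57 (2021), 867–891.

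[19] W. Veys, Introduction to the monodromy conjecture, arXiv:2403.03343.

[20] W. Veys, Vanishing of principal value integrals on surfaces, J. Reine Angew. Math. 598 (2006), 139–158.

[21] L. Wu, The strong monodromy conjecture for hyperplane arrangements, arXiv:2605.25335.
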